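# Constant-time exact dynamic sampling is equivalent to bounded total influence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feng, Vishnoi and Yin asked when an exact sample from a graphical model can be updated, after a local change to the model, in time proportional to the change. We answer this for permissive models of bounded degree. Four properties are equivalent: bounded total influence, coupling independence, exact local sampling in constant expected time, and exact dynamic sampling in constant expected time. No assumption on the growth of the graph is needed. We obtain constant-time dynamic and local samplers, linear-time exact samplers and subquadratic counting algorithms for antiferromagnetic two-spin systems up to uniqueness, and for colourings with fewer than $11\Delta/6$ colours. For the hardcore model the update time is also independent of the degree, and the uniqueness threshold is unconditionally sharp.

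## 1. Introduction

### 1.1 Setting

Fix integers $q,\Delta\ge2$ and $\kappa\in(0,1]$. A *model* has a finite set $V$ of $n$ variables and factors $\phi_e:[q]^e\to[0,1]$, indexed by distinct nonempty scopes $e\subseteq V$. Its graph $G$ joins two variables if they share a scope. The model is *admissible* if $G$ has maximum degree at most $\Delta$ and the following permissiveness condition holds.

> For every $v$ and every assignment to $V\setminus\{v\}$, some value of $v$ makes every factor containing $v$ at least $\kappa$.

Examples are models with all factors at least $\kappa$, proper colourings with $q\ge\Delta+1$, and hardcore models with fugacities at most $1/\kappa$.

A *pinning* $\tau$ assigns values to some variables. The others form its *free set* $U$. Put
$$Z^\tau=\sum_{\sigma\in[q]^V,\ \sigma\supseteq\tau}\ \prod_{e:\,e\cap U\ne\emptyset}\phi_e(\sigma_e),$$
and let $\mu^\tau$ be the corresponding distribution on $[q]^V$. Subscripts denote marginals. As in [CFGZZ], a pinning may violate factors that have no free variable. A *flip at $v$* is a pair $x=(\tau,\tau')$ of pinnings that have the same free set and differ exactly at $v$.

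An *update* replaces a pinned model $(\mathcal I,\tau)$ by $(\mathcal I',\tau')$. It comes with a set $D\subseteq V$ that contains the scopes of all added, deleted or changed factors, and all variables whose pinning changes. Isolated variables are trivial to add or remove, so we keep $V$ fixed.

A *dynamic sampler* receives $D$, access to $(\mathcal I',\tau')$, and an array $X\sim\mu_{\mathcal I}^\tau$. It modifies $X$ in place so that $X\sim\mu_{\mathcal I'}^{\tau'}$ exactly. As in [FVY], the update is chosen independently of $X$. A *local sampler* receives $D\subseteq V$ and access to $(\mathcal I,\tau)$, and outputs an exact sample from $\mu^\tau_D$.

We charge unit time for array access, real arithmetic, comparisons and coins of computed bias. Section 7 also uses square roots. Models are stored as incidence lists and pinnings as arrays.

### 1.2 Results

**Theorem 1.** For any family $\mathcal F$ of admissible models, the following are equivalent. All constants are uniform over $\mathcal F$ and over pinnings.

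- **(a) Bounded total influence.** There is $C$ such that every flip satisfies $\sum_{u\text{ free}}d_{\rm TV}(\mu_u^\tau,\mu_u^{\tau'})\le C$.
- **(b) Coupling independence.** For every flip, $\mu^\tau$ and $\mu^{\tau'}$ can be coupled with $O(1)$ expected disagreements.
- **(c) Local sampling.** There is a local sampler with expected time $O(|D|)$.
- **(d) Dynamic sampling.** There is a dynamic sampler for updates within $\mathcal F$ with expected time $O(|D|)$.

Given (a), the algorithms and constants depend only on $q,\Delta,\kappa,C$. The dynamic sampler stores nothing between updates except the sample.

Condition (a) is the $\ell_\infty$ form of spectral independence [ALO]. Condition (b) was introduced in [CZ] as a stronger property.

**Corollary 2.** Under (a) there are an exact sampler with expected time $O(n)$, a deterministic FPTAS for the partition function, and an FPRAS with expected time $O\big(n\,(n/\varepsilon^2)^{1-c}\big)$ for a constant $c>0$.

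**Corollary 3.** Conditions (a)–(d) and Corollary 2 hold for the following models, with fixed parameters, on graphs of maximum degree at most $\Delta\ge3$.

1. Proper $q$-colourings with $q\ge(11/6-\varepsilon_0)\Delta$, where $\varepsilon_0\approx10^{-5}$; or with $q\ge1.809\Delta$ and $\Delta\ge125$; or with $q\ge\Delta+3$ and girth at least a suitable constant.
2. Antiferromagnetic two-spin systems that are up-to-$\Delta$ unique with a positive gap, and the Ising model with $(\Delta-1)\tanh|\beta|<1$.
3. Matchings, at every activity.

The hardcore model gives an independent set $I$ the weight $\prod_{v\in I}\lambda_v$. Its uniqueness threshold is $\lambda_c(\Delta)=(\Delta-1)^{\Delta-1}/(\Delta-2)^\Delta$.

**Theorem 4.** Consider hardcore models of maximum degree at most $\Delta\ge3$.

1. Let $\delta\in(0,1)$, and suppose all fugacities stay at most $(1-\delta)\lambda_c(\Delta)$. An exact sample can be maintained under edge insertions, edge deletions and fugacity changes in expected time $O_\delta(1)$ per update. The restriction of an exact sample to a set $D$ can be generated in expected time $O_\delta(|D|)$. Both constants are independent of $n$ and $\Delta$.
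2. For any fixed uniform fugacity $\lambda\ge\lambda_c(\Delta)$, no exact dynamic sampler handles edge deletions in expected time bounded independently of $n$.

### 1.3 Previous results

To our knowledge, the best previous results were as follows.

- **Exact dynamic sampling.** Feng, Vishnoi and Yin [FVY] handle weak soft constraints, and the hardcore model with $\lambda\le1/(\sqrt2\Delta-1)$. They pose colourings and the uniqueness regime as open problems. Feng, Guo and Yin [FGY] handle systems whose spatial mixing is faster than the growth of neighbourhoods. This reaches uniqueness on graphs of subexponential growth, but not on general graphs.
- **Approximate dynamic sampling.** Feng, He, Sun and Yin [FHSY] maintain a Markov chain trajectory under Dobrushin–Shlosman-type conditions.
- **Exact local sampling.** On general graphs, the Anand–Jerrum sampler [AJ] reaches $\lambda<1/(\Delta-1)$. Liu, Wang and Yin [LWY] handle colourings with $q\ge65\Delta$, and Ising models within a constant factor of uniqueness.
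- **Exact static sampling.** For colourings, linear time was known for $q>3.637\Delta+1$ [BH], and coupling from the past reaches about $2.5\Delta$ colours [DLYZ]. Rapid mixing gives exact samplers in polynomial time [GLMP].
- **Subquadratic counting.** Chen, Chen, Liu and Zhang [CCLZ] reach $\lambda<1/(\Delta-1)$ and $q>65\Delta$. They ask whether $\lambda_c(\Delta)$ can be reached.
- **Coupling independence** implies an FPTAS [CFGZZ] and, for Potts and Holant models, zero-freeness [SS].

Our results answer the two problems of [FVY] named above and the question of [CCLZ]. The implication (a)⇒(b) also appears to be new.

The constants in Theorem 1 are very large, whereas several earlier algorithms are polynomial in $\Delta$. Our algorithms are sequential. We do not obtain the $O(\Delta^{1.5})$ update time for matchings that [FVY] also ask about.

### 1.4 Ideas

The proof has three steps.

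1. Under (a), the worst coupling cost is a self-bounding function of the free set. So we can thin the free set until it shatters, losing only a constant factor.
2. We approximate each ratio of partition functions to constant accuracy. The rescaled errors satisfy an exact polynomial system with small coefficients. A subcritical branching process then produces random signs whose means are exactly these errors.
3. These signs let us correct an approximate optimal transport on a sphere to an exact one.

Several ingredients come from earlier work. Shattering a random free set is used in [CLV2]. Choosing a sphere by averaging, and the recursion in Lemma 7, come from [CFGZZ]. The harmonic sum in Lemma 8 follows the sphere-revealing arguments of [CLMM, CFGZZ]. Controlling a perturbation by transport on a sphere also underlies [SS]. Subcritical recursive unbiased estimators are used for the local lemma in [LWYZZ].

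## 2. Preliminaries

Write $W$ for the Wasserstein distance with respect to Hamming distance, and $d(u,v)$ for distance in $G$. Juxtaposition denotes the union of pinnings.

To *sweep* a set $A$ in a configuration, visit its variables in order and give each the least value supplied by permissiveness. Afterwards every factor meeting $A$ is at least $\kappa$, because this holds just after its last variable in $A$ is visited. In particular, $Z^\tau>0$ for all $\tau$.

For a free variable $u$, let $w_u^\tau(c)$ be the product, at $u=c$, of the factors whose only free variable is $u$. Then
$$\mu_u^\tau(c)=w_u^\tau(c)\,Z^{\tau,u=c}/Z^\tau. \tag{1}$$
Put $p_0=\kappa^{(\Delta+1)2^\Delta}q^{-(\Delta+1)}$.

**Lemma 5.** If every factor in $w_u^\tau(c)$ is at least $\kappa$, then $\mu_u^\tau(c)\ge p_0$.

*Proof.* Let $A$ be the set of free neighbours of $u$, and condition on everything outside $A\cup\{u\}$. Set $u=c$ and sweep $A$. There are at most $(\Delta+1)2^\Delta$ factors meeting $A\cup\{u\}$, and each is now at least $\kappa$. There are at most $q^{\Delta+1}$ assignments to $A\cup\{u\}$, each of weight at most 1. ∎

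**Cutting at a sphere.** For a flip $x=(\tau,\tau')$ at $v$, put $r_x=Z^{\tau'}/Z^\tau$. Given $\ell\ge1$, split the free set into $A,S,O$, according as the distance from $v$ is less than, equal to, or greater than $\ell$. No scope meets both $A\cup\{v\}$ and $O$.

For $\eta\in[q]^S$, let $\tau_\eta$ extend $\tau$ by $\eta$ on $S$ and by the value 1 on $A$. Put $Y(\eta)=Z^{\tau_\eta}>0$. Let $J(\eta)$ be the sum, over assignments to $A$, of the product of the factors that meet $A\cup S$ but not $O$, evaluated using $\tau$ and $\eta$. Define $J'$ in the same way from $\tau'$. Then
$$r_x=\frac{\sum_\eta J'(\eta)Y(\eta)}{\sum_\eta J(\eta)Y(\eta)},\qquad \nu:=\mu_S^\tau\propto JY,\qquad \nu':=\mu_S^{\tau'}\propto J'Y. \tag{2}$$
Under either $\mu^\tau$ or $\mu^{\tau'}$, given $X_S=\eta$, the configurations $X_A$ and $X_O$ are independent and $X_O\sim\mu_O^{\tau_\eta}$.

If $\eta$ and $\zeta$ differ in one coordinate, then $y=(\tau_\eta,\tau_\zeta)$ is a flip at a vertex of $S$. We call it a *child* of $x$. Its free set is strictly smaller than that of $x$, and $r_y=Y(\zeta)/Y(\eta)$.

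## 3. From influence to coupling

We assume (a) from here through Section 5.2.

**Lemma 6.** There is $L=L(\Delta,C)$ such that every flip has a radius $\ell\le L$ with $W(\nu,\nu')\le1/8$.

*Proof.* Fix a model and a nonempty $B\subseteq V$. Let $W_B(x)$ be the least expected number of disagreements in $B$ over couplings of $\mu^\tau$ and $\mu^{\tau'}$. Let $f(U)$ be the maximum of $W_B(x)$ over all flips whose free set is *contained in* $U$. Then $f$ is nondecreasing.

*Step 1: $f$ is self-bounding.* We claim that
$$\sum_{u\in U}\big(f(U)-f(U\setminus\{u\})\big)\le Cf(U). \tag{3}$$
Take a flip $(\tau,\tau')$ attaining $f(U)$. If $u$ is not free in this flip, its term in (3) is zero.

If $u$ is free, couple its values $c,c'$ under the two measures so that they differ with probability $i_u=d_{\rm TV}(\mu_u^\tau,\mu_u^{\tau'})$. The pinnings $(\tau,u=c)$ and $(\tau',u=c')$ are one flip apart if $c=c'$, and two flips apart otherwise. These flips have free sets contained in $U\setminus\{u\}$. The triangle inequality gives $f(U)\le(1+i_u)f(U\setminus\{u\})$. So the term of $u$ is at most $i_uf(U)$, and (a) gives (3).

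*Step 2: thinning.* Let $V_p$ contain each variable independently with probability $p$, and put $\varphi(p)=\mathbb Ef(V_p)$. Differentiating and applying (3) gives
$$p\,\varphi'(p)=\mathbb E\sum_{u\in V_p}\big(f(V_p)-f(V_p\setminus\{u\})\big)\le C\varphi(p).$$
Hence $f(V)=\varphi(1)\le p^{-C}\varphi(p)$.

*Step 3: shattering.* Take $p=1/(2e\Delta)$. Let $M$ be the largest size of a component of $G[V_p]$ that meets $B$, or 0 if there is none. A vertex lies in at most $(e\Delta)^j$ connected sets of size $j$. So $\Pr[M\ge j]\le|B|2^{-j}$, and $\mathbb EM\le\log_2|B|+2$.

Let $\omega(m)$ be the maximum of $W_V(x)$ over flips with at most $m$ free variables. Consider a flip at $v$ with free set inside $V_p$. Its two measures are products over the components of its free set. They differ only at $v$ and on at most $\Delta$ components adjacent to $v$. A component that misses $B$ costs nothing. A component that meets $B$ costs at most $\omega(M)$, as one sees by pinning all other free variables. Thus $f(V_p)\le1+\Delta\omega(M)$, and every flip satisfies
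$$W_B(x)\le(2e\Delta)^C\big(1+\Delta\,\mathbb E\,\omega(M)\big). \tag{4}$$

*Step 4: two applications of (4).* First let $B$ consist of the free set of $x$ and its flipped vertex, and use the trivial bound $\omega(M)\le M+1$. This gives $\omega(m)\le K\log(m+2)$ for all $m$, where $K=K(\Delta,C)$.

Now let $B$ be the ball of radius $L$ around the flipped vertex, so that $|B|\le\Delta^{L+1}$. By (4), the improved bound on $\omega$ and Jensen's inequality,
$$W_B(x)\le(2e\Delta)^C\big(1+\Delta K\log(\log_2|B|+4)\big)=O(\log L).$$
Choose $L$ so that this is at most $L/8$. In an optimal coupling, one of the spheres of radii $1,\dots,L$ then has at most $1/8$ expected disagreements. ∎

Fix this $L$, and put $N=\Delta^{L+1}$.

**Lemma 7.** Every flip at $v$ has a coupling $(X,X')$ with
$$\mathbb E\sum_{u:\,X_u\ne X'_u}2^{d(u,v)/L}\le3N.$$
In particular, (a) implies (b).

*Proof.* Other components of $G$ can be coupled identically, so assume $G$ is connected. We use induction on the size of the free set. Cut at the radius from Lemma 6 and draw $(\eta,\eta')$ from an optimal coupling of $\nu$ and $\nu'$. The set $A\cup S\cup\{v\}$ contributes at most $2N$.

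Join $\eta$ to $\eta'$ by a shortest Hamming path. Each step is a child flip at a vertex within distance $L$ of $v$. By induction, it has a coupling of cost at most $2\cdot3N$ with weights centred at $v$. Compose these couplings on $O$. The total expected cost is at most $2N+6N/8\le3N$. ∎

**Lemma 8.** For each integer $R\ge2$, there is a deterministic rule that computes, from the ball of radius $R+1$ around the flipped vertex, a number $\hat r_x>0$ with
$$|\log(r_x/\hat r_x)|\le3Np_0^{-1}\,2^{-R/L}(1+R\log\Delta).$$

*Proof.* Cut at radius $R$. Choose $\eta\in[q]^S$ so that every factor that meets $S$ and has no free variable outside $S$ is at least $\kappa$. Extending $\tau$ by 1s and sweeping $S$ gives such an $\eta$. None of these factors contains $v$. Put $\hat r_x=Z^{\tau'\eta}/Z^{\tau\eta}$. The sum over $O$ cancels, so this is a local quantity.

We pin $S$ to $\eta$ one vertex at a time. Suppose a restriction $\xi$ of $\eta$ has been pinned and $k$ vertices of $S$ remain free. Lemma 7, applied to $(\tau\xi,\tau'\xi)$, shows that one of them, $u$, satisfies
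$$d_{\rm TV}(\mu_u^{\tau\xi},\mu_u^{\tau'\xi})\le3N2^{-R/L}/k.$$
Pin it next. By (1), this multiplies $Z^{\tau'\xi}/Z^{\tau\xi}$ by $\mu_u^{\tau'\xi}(\eta_u)/\mu_u^{\tau\xi}(\eta_u)$. Both probabilities are at least $p_0$ by Lemma 5. So the logarithm of the ratio changes by at most $3N2^{-R/L}/(p_0k)$. Sum over $k\le\Delta^R$. The order is used only in the analysis. ∎

## 4. Exact random signs for the errors

An *$m$-sign* is a $\pm1$ random variable with mean $m$. A 0-sign is *fair*. Put
$$\rho=\frac1{100N^2},\qquad \epsilon=\frac{\rho}{100N},\qquad s=\frac{0.03}{N}.$$
Fix $R$ in Lemma 8 so that $|\log(r_x/\hat r_x)|\le\epsilon$ for every flip. Define the *error* $b_x\in[-1,1]$ by
$$r_x=\hat r_x(1+\rho b_x).$$

Call a quantity *explicit* if it can be computed deterministically in constant time. For a polynomial $P=\sum_\alpha c_\alpha b^\alpha$ in indeterminates indexed by flips, put
$$\|P\|=\sum_\alpha|c_\alpha|\,2^{|\alpha|}.$$
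This norm is submultiplicative.

**Lemma 9.** For every flip $x$ there is an explicit polynomial $P_x$, of degree at most $N+1$ in the errors of $x$ and its children, such that $b_x=P_x(b)$ and $\|P_x\|\le1$.

*Proof.* Cut at any radius $\ell\le L$. For each $\eta\in[q]^S$, fix a shortest Hamming path from the all-1 assignment $\mathbf 1$ to $\eta$. Its steps are at most $N$ children $y$. Taking products over these steps, put
$$\hat Y(\eta)=\prod_y\hat r_y,\qquad h_\eta=\prod_y(1+\rho b_y).$$
Then $Y(\eta)=Y(\mathbf 1)\hat Y(\eta)h_\eta$ and $|\log h_\eta|\le N\epsilon$.

Define explicit distributions $\hat\nu\propto J\hat Y$ and $\hat\nu'\propto J'\hat Y$. Put
$$H=\sum_\eta\hat\nu(\eta)h_\eta,\qquad H'=\sum_\eta\hat\nu'(\eta)h_\eta,\qquad t=\frac{\sum_\eta J'(\eta)\hat Y(\eta)}{\hat r_x\sum_\eta J(\eta)\hat Y(\eta)}.$$
By (2),
$$\nu(\eta)=\frac{\hat\nu(\eta)h_\eta}{H},\qquad\nu'(\eta)=\frac{\hat\nu'(\eta)h_\eta}{H'},\qquad(1+\rho b_x)H=tH'. \tag{5}$$

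So $\hat\nu$ and $\hat\nu'$ are within total variation distance $2N\epsilon$ of $\nu$ and $\nu'$ respectively. Hence $W(\hat\nu,\hat\nu')\le W(\nu,\nu')+4N^2\epsilon$. By Lemma 6, some $\ell\le L$ has $W(\hat\nu,\hat\nu')\le1/4$. Fix the least such $\ell$ and an optimal coupling $\Gamma$ of $\hat\nu$ and $\hat\nu'$. Both are explicit, since they come from linear programs of constant size.

Route the mass of $\Gamma$ along shortest Hamming paths. This gives explicit flows $F_y\ge0$ on the children, with
$$\sum_yF_y\le\frac14,\qquad H'-H=\sum_{y=(\tau_\eta,\tau_\zeta)}F_y\,(h_\zeta-h_\eta).$$
Since $r_y=Y(\zeta)/Y(\eta)$, the true errors satisfy
$$h_\zeta=\gamma_y(1+\rho b_y)h_\eta,\qquad\text{where }\gamma_y=\hat r_y\hat Y(\eta)/\hat Y(\zeta)\text{ is explicit.} \tag{6}$$
The last identity in (5) says that $\rho b_xH=(t-1)H+t(H'-H)$. Substituting gives
$$b_x=(1-H)b_x+\frac{t-1}{\rho}H+t\sum_{y=(\tau_\eta,\tau_\zeta)}F_y\,h_\eta\Big(\frac{\gamma_y-1}{\rho}+\gamma_yb_y\Big). \tag{7}$$
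Let $P_x$ be the right side, with the errors regarded as indeterminates.

By (5) and (6), $|\log t|$ and $|\log\gamma_y|$ are at most $(2N+1)\epsilon$. So $|t-1|$ and $|\gamma_y-1|$ are at most $4N\epsilon=\rho/25$. Also
$$\|h_\eta-1\|\le(1+2\rho)^N-1\le s, \tag{8}$$
and the same bound holds for every convex combination of the $h_\eta$, including $H$ and $H'$. Therefore
$$\|P_x\|\le2s+\frac{1+s}{25}+\frac{1.01}{4}(1+s)(0.04+2.02)<1.\qquad∎$$

Define a recursive procedure.

> **Sign$(x)$.** Choose the monomial $c\,b_{y_1}\cdots b_{y_j}$ of $P_x$ with probability $|c|$, and return $\operatorname{sgn}(c)\prod_{i}\mathrm{Sign}(y_i)$, using independent calls. With the remaining probability, return a fair sign.

A call to a child changes at most $N$ entries of the pinning array, and restores them on return. So each call does constant work apart from its subcalls.

**Lemma 10.** Sign$(x)$ returns a $b_x$-sign. It makes at most 2 calls in expectation. The probability that it makes more than $k$ calls is at most $e^{-c_0k}$, for a constant $c_0>0$.

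*Proof.* Whatever has happened before, a call requests at most $N+1$ subcalls, and their expected number is
$$\sum_\alpha|c_\alpha||\alpha|\le\|P_x\|/2\le1/2. \tag{9}$$
So the expected number of calls at depth $j$ is at most $2^{-j}$. If there are more than $k$ calls, the first $k$ calls must request at least $k$ subcalls. Azuma's inequality gives the tail bound.

Let $m_x$ be the mean of the output. By independence, $m_x=P_x(m)$ for every flip $x$. By (9), the map $P=(P_x)_x$ is $\frac12$-Lipschitz in the sup norm on the cube $[-1,1]^{\{\text{flips}\}}$. Both $m$ and $b$ are fixed points in this cube, so $m=b$. ∎

**Lemma 11.** Let $\hat\pi$ be an explicit distribution on a set of constant size. For each $i$ in its support, let $Q_i$ be an explicit polynomial with $\|Q_i-1\|\le1/2$. Suppose its indeterminates are indexed by flips that differ from the stored pinning in $O(1)$ entries. Then we can sample exactly from $\pi(i)\propto\hat\pi(i)Q_i(b)$ in constant expected time.

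*Proof.* Draw $i\sim\hat\pi$. Generate a $(Q_i(b)-1)$-sign by choosing a monomial of $Q_i-1$ and calling Sign as above. Accept if the sign is $+1$, and otherwise repeat. The acceptance probability is $Q_i(b)/2\ge1/4$. ∎

## 5. Proof of Theorem 1

### 5.1 Local sampling: (a)⇒(c)

Let $u$ be free under $\tau$. For $c\ne1$, let $x_c$ be the flip from $(\tau,u=1)$ to $(\tau,u=c)$. By convention, put $r_{x_1}=\hat r_{x_1}=1$ and $b_{x_1}=0$. By (1),
$$\mu_u^\tau(c)\propto w_u^\tau(c)\,\hat r_{x_c}\,(1+\rho b_{x_c}).$$
Lemma 11 samples this distribution in constant expected time. Sample the free variables of $D$ in turn, pinning each to its sampled value.

### 5.2 Dynamic sampling: (a)⇒(d)

We first handle a single flip $x=(\tau,\tau')$. We use the radius and the notation from the proof of Lemma 9.

The coupling $\Gamma$ defines a Markov kernel $\Gamma(\zeta\mid\eta)=\Gamma(\eta,\zeta)/\hat\nu(\eta)$. Applied to the true law $\nu$, it produces
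$$\nu^+(\zeta)=\frac{\hat\nu'(\zeta)\,g_\zeta}{H},\qquad\text{where }g_\zeta=\sum_\eta\frac{\Gamma(\eta,\zeta)}{\hat\nu'(\zeta)}h_\eta.$$
Here $\zeta$ ranges over the support of $\hat\nu'$, and $g_\zeta$ is a convex combination of the $h_\eta$.

To correct $\nu^+$ to $\nu'$, put $\theta=1/(4N)$ and
$$\pi=\frac{\nu'-(1-\theta)\nu^+}{\theta}.$$
By (5),
$$\pi(\zeta)=\frac{\hat\nu'(\zeta)\,Q_\zeta(b)}{HH'},\qquad\text{where }Q_\zeta=\frac{Hh_\zeta-(1-\theta)H'g_\zeta}{\theta}.$$
By (8),
$$\|Q_\zeta-1\|\le\frac{\|Hh_\zeta-1\|+\|H'g_\zeta-1\|}{\theta}\le8N(2s+s^2)<\frac12.$$
So $\pi$ is nonnegative. It has total mass 1 by definition, and Lemma 11 samples it in constant expected time.

> **Transport$(x,X)$**, for $X\sim\mu^\tau$.
> 1. Put $\eta=X_S$. With probability $1-\theta$, draw $\eta'\sim\Gamma(\cdot\mid\eta)$. Otherwise draw $\eta'\sim\pi$.
> 2. Overwrite $X_A$ with 1s. Take a shortest Hamming path $\eta=\eta_0,\dots,\eta_k=\eta'$. For $j=1,\dots,k$, call Transport$\big((\tau_{\eta_{j-1}},\tau_{\eta_j}),X\big)$.
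> 3. Set $X_v=\tau'_v$, and draw $X_A\sim\mu_A^{\tau'\eta'}$ by enumeration.

**Lemma 12.** Transport outputs $X\sim\mu^{\tau'}$ in constant expected time.

*Proof.* Let $K$ bound the expected work outside the recursive calls to Transport. We prove correctness and the time bound $3K$ by induction on the size of the free set.

The law of $\eta'$ is $(1-\theta)\nu^++\theta\pi=\nu'$. Step 1 sees $X$ only through $X_S$. So, conditionally on $(\eta,\eta')$, the array has law $\mu^{\tau_\eta}$ once $X_A$ is overwritten. By induction, under the same conditioning, it has law $\mu^{\tau_{\eta_j}}$ after the $j$th call. Thus $X_S\sim\nu'$ at the end, and given $X_S$, the pair $(X_A,X_O)$ has the correct product law.

By (5), $\nu\le e^{2N\epsilon}\hat\nu$. Therefore
$$\mathbb Ek\le e^{2N\epsilon}/4+\theta N\le2/3.$$
Given $(\eta,\eta')$, each recursive call receives a correctly distributed input, so its expected cost is at most $3K$. By linearity of expectation, the total is at most $K+\frac23\cdot3K=3K$. ∎

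Now take a general update. Let $\sigma$ be the pinning that agrees with $\tau$ outside $D$ and with $X$ on $D$. Given $X_D$, the array has law $\mu_{\mathcal I}^\sigma$. This equals $\mu_{\mathcal I'}^\sigma$, since every changed factor lies inside $D$.

Draw an independent $\xi\sim(\mu_{\mathcal I'}^{\tau'})_D$ with the local sampler. Change the pinned values on $D$ from $X_D$ to $\xi$ by at most $|D|$ calls to Transport in $\mathcal I'$. Given $\xi$, the result has law $\mu_{\mathcal I'}^{\tau'}(\cdot\mid X_D=\xi)$. Its unconditional law is therefore $\mu_{\mathcal I'}^{\tau'}$, and the expected time is $O(|D|)$.

### 5.3 The converses

**(d)⇒(b)⇒(a).** A flip is an update with $|D|=1$. The input and output of the dynamic sampler form a coupling, and the number of disagreements is at most the running time. In any coupling, the expected number of disagreements bounds the total influence.

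**(c)⇒(a).** Suppose the local sampler takes expected time at most $T|D|$. Cut a flip at radius 2, so that $|A\cup S|\le\Delta^2$.

In $J(\eta)$ and $J'(\eta)$, the factors that miss $A$ are the same. The sum over $[q]^A$ of the product of the other factors lies in $[\kappa^{\Delta2^\Delta},q^\Delta]$, by sweeping. So $p_0J\le J'\le J/p_0$. By (2), $\nu'=g\nu$ for a function $g$ with $0\le g\le p_0^{-2}$. The law of $X_O$ given $X_S$ is the same under both measures. Hence, for $u\in O$,
$$\mu_u^{\tau'}(c)-\mu_u^\tau(c)=\mu_u^\tau(c)\big(\mathbb E_{\mu^{\tau,u=c}}\,g(X_S)-\mathbb E_{\mu^\tau}\,g(X_S)\big). \tag{10}$$

Run the local sampler for $D=S$ on $\tau$ and on $(\tau,u=c)$, with the same randomness. The outputs agree unless the first run reads entry $u$ of the pinning array. Let $a_u$ be the probability that it does. Then $\sum_ua_u\le T\Delta^2$, and the bracket in (10) has absolute value at most $p_0^{-2}a_u$. The total influence is therefore at most $\Delta^2+p_0^{-2}T\Delta^2$.

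This proves Theorem 1. ∎

## 6. The corollaries

**Proof of Corollary 2.** For exact sampling, take $D=V$ in (c).

For counting, sum (1) over $c$. In the notation of Section 5.1,
$$Z^\tau/Z^{\tau,u=1}=\sum_cw_u^\tau(c)\,\hat r_{x_c}(1+\rho b_{x_c}).$$
Pinning the variables to 1 in turn writes the partition function as a product of $n$ such sums, each with explicit nonnegative coefficients.

The map $P$ preserves the cube and contracts it by a factor $1/2$. Iterating it $k$ times from 0 therefore gives $b_x$ to within $2^{-k}$, in time $2^{O(k)}$. Taking $k=O(\log(n/\varepsilon))$ gives an FPTAS.

For the FPRAS, by Chebyshev's inequality it suffices to have independent unbiased estimates of these $O(n)$ errors, each with variance at most $1/T$, where $T=O(n/\varepsilon^2)$. We aggregate runs of Sign, following the idea of [CCLZ].

Each call of Sign chooses among at most a constant number $M\ge2$ of options, with explicit probabilities. Enumerate all histories of the first $k=\lfloor\frac12\log_MT\rfloor$ calls. The finished histories contribute a known amount to $b_x$. The unfinished ones have a known total probability $a\le e^{-c_0k}$.

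If $a>0$, draw $\lceil aT\rceil$ unfinished histories from their conditional distribution and complete them independently. Add $a$ times their average output to the known amount. This estimate is unbiased and has variance at most $a^2/\lceil aT\rceil\le1/T$.

Selecting, replaying and completing a history takes expected time $O(k)$, since only $O(k)$ calls are pending. The cost per error is $O\big(k(\sqrt T+Te^{-c_0k})\big)=O(T^{1-c})$ for some $c>0$. ∎

**Proof of Corollary 3.** All these models are admissible. For matchings, use the hardcore model on the line graph. It remains to quote (a) or (b).

For colourings, [CFGZZ] give (b), under all pinnings, in the three stated regimes. They use the couplings of Chen, Delcourt, Moitra, Perarnau and Postle and of Carlson and Vigoda, and [CLMM] for large girth.

Total influence is bounded independently of $n$ for the stated two-spin systems by [CLV1], and for matchings by [CLV2]. These bounds are stated for feasible pinnings, which suffices. For two-spin systems, delete the edges between pinned vertices. For matchings, delete the other pinned edges and the vertices covered by those pinned as present. If this deletes an endpoint of the flipped edge, replace that endpoint by a new leaf. These operations preserve the influences and the degree bound, and they make both pinnings feasible. ∎

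## 7. The hardcore model at all degrees

Put $\lambda=(1-\delta)\lambda_c(\Delta)$ in Sections 7.1 and 7.2. The quantity $\Delta\lambda_c(\Delta)$ decreases from 12 to $e$ as $\Delta$ grows. In particular, $\lambda\le4$ and $\Delta\lambda\le12$.

In this section $\mu_U$ denotes the hardcore distribution on $G[U]$. A *state* is a pair $x=(U,v)$ with $v\in U$. Put $\lambda_x=\lambda_v$, and let $p_x$ be the probability that $v$ is occupied under $\mu_U$. If $u_1,\dots,u_j$ are the neighbours of $v$ in $U$, the *children* of $x$ are
$$y_i=(U\setminus\{v,u_1,\dots,u_{i-1}\},\,u_i).$$
Sums and products over $y$ range over the children of $x$. Let $z_x$ be the square root of the probability, under $\mu_{U\setminus\{v\}}$, that no $u_i$ is occupied. The chain rule gives Weitz's recursion [W]:
$$p_x=\frac{\lambda_xz_x^2}{1+\lambda_xz_x^2},\qquad z_x^2=\prod_y(1-p_y). \tag{11}$$

### 7.1 Reduction to one coin

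A *$p$-coin* shows heads with probability $p$. The following procedures make the recursive coupling on Weitz's tree (see [CF]) algorithmic.

> **Delete$(x)$**, for $I\sim\mu_U$. If $v\in I$, remove it and call Insert$(y_j),\dots,$ Insert$(y_1)$.
>
> **Insert$(x)$**, for $I\sim\mu_{U\setminus\{v\}}$. Flip a $p_x$-coin. On heads, call Delete$(y_1),\dots,$ Delete$(y_j)$, and then add $v$ to $I$.

Under $\mu_U$, the set $I\setminus\{v\}$ has law $\mu_{U\setminus\{v\}}$ given $v\notin I$, and law $\mu_{U\setminus\{v,u_1,\dots,u_j\}}$ given $v\in I$. By induction on $|U|$, Delete outputs $\mu_{U\setminus\{v\}}$ and Insert outputs $\mu_U$.

A call is *active* if it adds or removes its own vertex. For either procedure, the expected total number of active calls satisfies $A_x=p_x(1+\sum_yA_y)$.

**Lemma 13.** Every state has $A_x\le121\lambda/\delta$.

*Proof.* Put $d=\Delta-1$. First suppose $x$ has at most $d$ children, which holds whenever $x$ is itself a child. Put $\bar p=\frac1d\sum_yp_y$ and $R=\lambda_xz_x^2\le4$. By (11) and the AM–GM inequality, $R\le\lambda(1-\bar p)^d$.

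On $[0,1]$, the function $(1-p)^d(d^2p-1)$ has its maximum $1/\lambda_c(\Delta)$ at $p=1/d$. So $R(d^2\bar p-1)\le1-\delta$. By Cauchy–Schwarz,
$$\Big(\sum_y\sqrt{p_xp_y}\Big)^2\le\frac{Rd^2\bar p}{1+R}\le1-\frac\delta{1+R}\le\Big(1-\frac\delta{10}\Big)^2.$$
Since $p_x\le\lambda$, induction gives $A_x\le(10/\delta)\sqrt{\lambda p_x}\le10\lambda/\delta$. For an arbitrary state, $A_x\le\lambda(1+10\Delta\lambda/\delta)\le121\lambda/\delta$. ∎

A pinned hardcore model is $\mu_U$, where $U$ is the set of free vertices with no occupied pinned neighbour. A flip changes $U$ by at most $\Delta$ vertices. So Lemma 13 gives (b), and Theorem 1 proves Theorem 4(1) for $\Delta$ below any bound that depends only on $\delta$.

We may therefore assume that $\Delta$ is large enough that
$$\lambda\le1/6,\qquad\Delta\lambda\le\alpha:=(1-\delta/2)e. \tag{12}$$

**Lemma 14.** Under (12), a $p_x$-coin can be flipped in expected time $O_\delta(1)$, given a membership array for $U$.

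This lemma implies Theorem 4(1). Insert and Delete make at most $1+\Delta A_x=O_\delta(1)$ calls in expectation, and spend $O(\Delta)$ further time per active call. So they take expected time $O_\delta(1)$.

Given an update on $D$, condition on $I\cap D$. Let $B$ be the set of neighbours of $I\cap D$ outside $D$, so that $\mathbb E|B|\le\Delta\lambda|D|\le12|D|$. Then $I\setminus D$ has law $\mu_{V\setminus(D\cup B)}$, which is the same in the old and new models. Insert the vertices of $D\cup B$ one at a time in the new model.

For local sampling, process $D$ in order, starting from $U=V$. A vertex $v$ no longer in $U$ is unoccupied. Otherwise flip its coin and remove it from $U$, together with its neighbours if the coin shows heads. The expected cost per vertex is $O_\delta(1)+O(\lambda\Delta)$.

### 7.2 Proof of Lemma 14

We use Huber's linear Bernoulli factory [H]; see also [NP]. For fixed $K>1$ and $\gamma>0$, it turns independent $p$-coins with $Kp\le1-\gamma$ into a $Kp$-coin, using $O_{K,\gamma}(1)$ expected flips and operations.

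It also *amplifies signs*: from $m$-signs with $|Km|\le3/4$ we can make a $Km$-sign. To do so, multiply the $\frac{1+m}2$-coin by $\frac{2K}{K+1}$, complement it, multiply by $\frac{K+1}2$, and complement again. The result is a $\frac{1+Km}2$-coin. Also, a $p$-coin gives a $p$-sign: output $+1$ on heads and a fair sign on tails.

**Contraction.** By (11), $z$ is a fixed point of the map
$$F_x(a)=\prod_y(1+\lambda_ya_y^2)^{-1/2}.$$
For $a$ with entries in $[0,1]$, we have $F_x(a)\ge e^{-\alpha/2}>1/4$. Put $\sigma=\sum_y\log(1+\lambda_ya_y^2)$. By Cauchy–Schwarz and the inequality $t/(1+t)^2\le\log(1+t)$,
$$\sum_y|\partial_yF_x(a)|=e^{-\sigma/2}\sum_y\frac{\lambda_ya_y}{1+\lambda_ya_y^2}\le e^{-\sigma/2}\sqrt{\alpha\sigma}\le\sqrt{\alpha/e}=:1-4c. \tag{13}$$
This is a discrete form of the square-root contraction in [MP].

**A first approximation.** Let $\Pi$ be a random multiset of children with independent multiplicities. The multiplicity of $y$ is negative binomial, with generating function $(1+\lambda_y(1-t))^{-1/2}$. Then
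$$F_x(a)=\mathbb E\prod_{y\in\Pi}(1-a_y^2),\qquad\mathbb E|\Pi|\le\frac\alpha2,\qquad M_x:=\mathbb E\,4^{|\Pi|}=\prod_y(1-3\lambda_y)^{-1/2}\le e^{3\alpha}. \tag{14}$$
Tilting the law of $\Pi$ by $4^{|\Pi|}/M_x$ replaces $\lambda_y$ by $4\lambda_y/(1-3\lambda_y)\le8\lambda_y$. Both laws can be sampled in expected time $O(\Delta)$.

In this section put $\rho=ce^{-3\alpha}$, and fix $k$ with $(1-4c)^k\le c\rho/2$. Let $a=F^k(\mathbf 1)$ and $a'=F(a)$. By (13), $\|z-a\|_\infty$ and $\|a'-a\|_\infty$ are at most $c\rho/2$.

Recursing on (14) to depth at most $k+1$ gives $a_x$-coins and $a'_x$-coins in expected time $O_\delta(\Delta)$. Using the multiplicity of a single child $y$, twice, gives a $(1+\lambda_ya_y^2)^{-1}$-coin.

**The error.** Write $z=a+\rho b$, so that $|b_x|\le1$. In the identity $z_x=\mathbb E\prod_{y\in\Pi}(1-z_y^2)$, expand each factor into four terms:
$$1-z_y^2=(1-a_y^2)-\rho a_yb_y-\rho a_yb_y-\rho^2b_y^2. \tag{15}$$
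The expansion converges absolutely, since $M_x<\infty$. Grouping by degree in $b$ gives
$$b_x=\frac{a'_x-a_x}{\rho}-\sum_yw_yb_y+E_x,\qquad w_y=\frac{\lambda_y\,a'_x\,a_y}{1+\lambda_ya_y^2}, \tag{16}$$
where $\rho E_x$ collects the terms of degree at least 2. By (13), $w:=\sum_yw_y\le1-4c$.

To generate a $b_x$-sign, choose one of the following three branches. Whenever no output is specified, output a fair sign.

1. *With probability $c$.* Choose with equal probability between a $(2a'_x-1)$-sign and a $(1-2a_x)$-sign. This gives $(a'_x-a_x)$-signs. Amplify them by $1/(c\rho)$ and output the result.

2. *With probability $1-2c$.* Put $\Lambda=\sum_y\lambda_y$, and proceed only if $\Lambda>0$. A *trial* chooses $y$ with probability $\lambda_y/\Lambda$, and then succeeds with probability $a'_xa_y/(1+\lambda_ya_y^2)\ge1/20$. So a trial is a $w/\Lambda$-coin. Multiply it by $\Lambda/\alpha\le1$, and then use the factory to obtain a $w/(1-2c)$-coin. On heads, run fresh trials until one succeeds; this selects $y$ with probability $w_y/w$. Output minus a recursively generated $b_y$-sign.

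3. *With probability $c$.* Draw $\Pi$ from the tilted law. For each of its elements, choose one of the four terms in (15) uniformly. Let $j$ be the total degree in $b$. If $j\ge2$, continue with probability $M_x\rho^{j-1}/c\le1$. Output a product of independent signs whose means are the chosen terms with their powers of $\rho$ removed. This uses $j$ recursive calls.

By induction on $|U|$, the three branches contribute exactly the three terms of (16) to the mean. The expected number of recursive calls is at most
$$w+\max_{j\ge2}\,jM_x\rho^{j-1}\le(1-4c)+2c=1-2c.$$
All other work takes expected time $O_\delta(\Delta)$. So a $b_x$-sign takes expected time $O_\delta(\Delta)$.

**The coin.** An equal mixture of an $(a_x-1)$-sign and a $\rho b_x$-sign has mean $(z_x-1)/2$. Since $|z_x-1|\le3/4$, we can amplify it by 2. The resulting sign is $+1$ with probability $z_x/2$.

Put $R=\lambda_xz_x^2=4\lambda_x(z_x/2)^2\le1/6$. To flip an $R$-coin, first flip a $4\lambda_x$-coin, and only on heads flip two $z_x/2$-coins. The expected time is $O(1)+4\lambda\cdot O_\delta(\Delta)=O_\delta(1)$.

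Finally, flip $R$-coins until the first tails. The number of heads is odd with probability $R/(1+R)=p_x$. ∎

### 7.3 Proof of Theorem 4(2)

Suppose edge deletions can be handled in constant expected time at a uniform fugacity $\lambda\ge\lambda_c(\Delta)$. The two measures of a flip are hardcore distributions on induced subgraphs that differ by at most $\Delta$ vertices. Isolating those vertices takes at most $\Delta^2$ edge deletions. So (b) holds, and hence (a) and Lemma 8 hold.

Put $d=\Delta-1$. Let $r_j$ be the probability that the root of the complete $d$-ary tree of depth $j$ is unoccupied. This is the ratio $r_x$ for the flip, from unoccupied to occupied, of an extra vertex attached to the root.

Apply the proof of Lemma 8 with $R=j+1$ and $\eta$ all unoccupied. The trees of depths $j$ and $j+1$ give the same $\hat r_x$. Hence $|r_{j+1}-r_j|$ decays exponentially in $j$.

We have $r_{j+1}=g(r_j)$, where $g(r)=1/(1+\lambda r^d)$ and $r_{-1}=1$. So $r_j$ converges to the fixed point $r_*$ of $g$. Since $g$ is injective and $r_0\ne1$, consecutive differences are nonzero. The ratios of their absolute values tend to $|g'(r_*)|=d(1-r_*)$.

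Finally, $\lambda=(1-r_*)/r_*^{d+1}\ge\lambda_c(\Delta)$ forces $r_*\le1-1/d$. So $|g'(r_*)|\ge1$, which contradicts exponential decay. ∎
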